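\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\av}{\operatorname{av}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}{\noindent{\bf Proof}\quad}
\newcommand{\qed}{\hfill$\square$\medskip}

\title{\bf A characterization of $L^p$-bounded symbol classes\\ with mixed homogeneities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which tame subclasses of the exotic symbol class $S^0_{\rho,\rho}$ act on $L^p$. For a class given by a semialgebraic H\"ormander metric, or more generally a tame one, boundedness for one $p\ne2$ implies boundedness for all $1<p<\infty$. It holds exactly when, at each point $x$, the symbols obey a Marcinkiewicz condition with respect to a bounded number of affine hyperplanes. An equivalent test is that frequency space has polylogarithmic volume growth. The sufficiency needs no tameness, and no regularity of the hyperplanes in $x$. It rests on a strong maximal theorem for convex sets whose orientations vary from point to point.
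\end{abstract}

\section{Introduction}

Singular integrals with several homogeneities appear when elliptic and subelliptic operators are composed. Their $L^p$ theory has been built one class at a time, notably by Phong and Stein \cite{PS}, M\"uller, Ricci and Stein \cite{MRS}, Stein and Yung \cite{SY}, Wang \cite{W}, and Nagel, Ricci, Stein and Wainger \cite{NRSW}. On $L^2$ there is a general theory of symbol classes, due to Beals and Fefferman \cite{BF} and H\"ormander \cite{H}. The question of which general classes act on $L^p$ was taken up by Beals, who gave necessary conditions \cite{B1} and sufficient conditions \cite{B2}. The latter, like those of Nagel and Stein \cite{NS}, belong to one-parameter Calder\'on--Zygmund theory. For recent estimates with a loss of derivatives, see \cite{CDM}.

We give a condition that is both necessary and sufficient, for all tame classes lying inside the exotic class. Fix $0\le\rho<1$, put $\jx=1+|\xi|$, and consider
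\begin{equation}
T_\sigma f(x)=\int_{\R^n}e^{2\pi i x\cdot\xi}\sigma(x,\xi)\widehat f(\xi)\,d\xi .
\end{equation}

$\diamond$ {\small We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Implicit constants may depend on the metric, the Lebesgue exponent and symbol seminorms, but not on points or scales.}

\medskip
\noindent{\bf Symbol class $S(g)$:}\quad A {\it metric of type $\rho$} is a measurable family of Euclidean norms $g_X$ on $\R^n\times\R^n$, indexed by $X=(x,\xi)$, such that
\begin{equation}\label{type}
\jx^{-1}|v|\lesssim g_X(y,v)\lesssim \jx^{\rho}|y|+\jx^{-\rho}|v|
\end{equation}
and, for some $0<c\le1$,
\begin{equation}\label{slow}
g_X(Y-X)\le c\quad\Longrightarrow\quad g_Y\sim g_X .
\end{equation}
A smooth function $\sigma$ belongs to $S(g)$ if
\begin{equation}\label{symbol}
|\partial_{Z_1}\cdots\partial_{Z_l}\sigma(X)|\le C_l\,g_X(Z_1)\cdots g_X(Z_l)
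\end{equation}
for all $l\ge0$ and $Z_i\in\R^{2n}$. This is H\"ormander's class $S(1,g^2)$. By (\ref{type}) it contains the classical multipliers of order zero and is contained in $S^0_{\rho,\rho}$. Equivalent norms define the same class. The {\it vertical norm} is
\[
|v|_{x,\xi}=g_{(x,\xi)}(0,v).
\]

The full class $S^0_{\rho,\rho}$ is bounded on $L^p$ only for $p=2$; see \cite[Chapter VII]{S}. Following a suggestion of Stein, Wang \cite{W} proved $L^p$-boundedness for the subclass given on $\R^n=\prod_i\R^{n_i}$ by
\begin{equation}\label{Wang}
g_X(y,v)\sim\jx^\rho|y|+\sum_i\frac{|v_i|}{|\xi_i|+\jx^\rho}.
\end{equation}
The following property separates these two examples.

\medskip
\noindent{\bf Flatness}\quad{\it The metric $g$ is flat if there are constants $J,C$ with this property. For each $x$ there exist unit vectors $a_j=a_j(x)$ and numbers $b_j=b_j(x)$, $1\le j\le J$, such that
\begin{equation}\label{flat}
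|v|_{x,\xi}\le C\sum_{j=1}^J\frac{|a_j\cdot v|}{|a_j\cdot\xi-b_j|}
\end{equation}
for all $v$ and all $\xi$ off the hyperplanes $a_j\cdot\xi=b_j$.}

\medskip
No regularity in $x$ is required of the hyperplanes, and they need not be transversal.

\medskip
\noindent{\bf Theorem One}\quad{\it Let $g$ be a flat metric of type $\rho$. Suppose that, for some $N$,
\begin{equation}\label{temp}
|v|_{y,\xi}\lesssim\big(1+\jx^\rho|x-y|\big)^N|v|_{x,\xi}.
\end{equation}
Then $T_\sigma$ is bounded on $L^p(\R^n)$ for every $\sigma\in S(g)$ and every $1<p<\infty$.}

\medskip
For the converse, fix a polynomially bounded o-minimal expansion of the real field in which $t\mapsto t^\rho$ is definable. We call $g$ {\it tame} if the function $(x,\xi,v)\mapsto|v|_{x,\xi}$ is definable. By Miller's theorem \cite{M}, this covers every metric written with finitely many algebraic operations, real powers, absolute values and analytic functions on compact boxes. Define
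\begin{equation}
V(R)=\sup_x\int_{|\xi|\le R}\frac{d\xi}{\operatorname{vol}\{v:|v|_{x,\xi}\le1\}} .
\end{equation}

\noindent{\bf Theorem Two}\quad{\it For a tame metric $g$ of type $\rho$, the following are equivalent.
\begin{enumerate}
\item[\rm(i)] For some $p\in(1,\infty)$, $p\ne2$, every $T_\sigma$ with $\sigma\in S(g)$ is bounded on $L^p$.
\item[\rm(ii)] For all $p\in(1,\infty)$, every $T_\sigma$ with $\sigma\in S(g)$ is bounded on $L^p$.
\item[\rm(iii)] $g$ is flat.
\item[\rm(iv)] $V(R)=O((\log R)^n)$ as $R\to\infty$.
\item[\rm(v)] $V(R)=O(R^\varepsilon)$ as $R\to\infty$, for every $\varepsilon>0$.
\end{enumerate}}

Thus every tame $L^p$-bounded class owes its boundedness to a Marcinkiewicz condition, and boundedness can be decided by computing one integral. Moreover, any two such classes can be composed.

\begin{cor}\label{alg}
Let $g^1,g^2$ be tame metrics of type $\rho$, each satisfying {\rm(i)}. There is a tame metric $g$ of type $\rho$ with $S(g^1)\cup S(g^2)\subset S(g)$ whose operators form an algebra and are bounded on $L^p$ for $1<p<\infty$.
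\end{cor}

\begin{remark}\rm
Theorem One applies to (\ref{Wang}), with the coordinate hyperplanes. It also applies, with $\rho=\frac12$ and $N=1$, to
\[
g_X(y,v)\sim\jx^{1/2}|y|+\frac{|v|}{\jx}+\sum_j\frac{|u_j(x)\cdot v|}{|u_j(x)\cdot\xi|+\jx^{1/2}},
\]
where the $u_j$ are finitely many bounded Lipschitz vector fields. When they form a frame of a smooth distribution, this class contains the order zero symbols of \cite{SY}. No rank or bracket condition is needed, so several distributions may be treated at once.
\end{remark}

\begin{remark}\rm
Tameness cannot be dropped from Theorem Two. On the line, the vertical norm $|v|/(1+\min_{k\ge0}|\xi-2^k|)$ is not flat, yet its multipliers are bounded on all $L^p$, $1<p<\infty$, by Sj\"ogren and Sj\"olin \cite{SS}. Multipliers on the line with arbitrary singular sets are studied in \cite{BCD}. We make no claim about metrics that violate (\ref{type}).
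\end{remark}

Several ideas in the proofs are classical. The control of multipliers by a geometric maximal function through weights is due to C\'ordoba and Fefferman \cite{CF2}, and so is the slicing of rectangles ordered by height \cite{CF1}. We build weights by the iteration of Rubio de Francia \cite{RdF}. The use of Besicovitch sets follows Fefferman \cite{F}. The new ingredients are the ellipsoids of Lemma \ref{ell}, the maximal theorem for varying orientations (Lemma One), and the classification in Section 6.

Section 2 attaches finitely many ellipsoids to each dyadic piece of a flat metric. Section 3 proves the maximal theorem. Section 4 derives weighted estimates for the partial operators, and Section 5 deduces Theorem One. Section 6 proves Theorem Two and Corollary \ref{alg}, using a counterexample whose proof is given in Section 7.

\section{Geometric estimates for the dyadic pieces}

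Let $g$ be flat. The dual norm $|y|^*_{x,\xi}=\max\{y\cdot v:|v|_{x,\xi}\le1\}$ satisfies
\begin{equation}\label{dual}
\jx^\rho|y|\lesssim|y|^*_{x,\xi}\lesssim\jx|y| .
\end{equation}
Fix $x$ and write $\ell_j(\xi)=a_j\cdot\xi-b_j$. Call $I\subset\{1,\dots,J\}$ a {\it basis} if $(a_i)_{i\in I}$ is a basis of $\R^n$. In that case $(\nu_i^I)_{i\in I}$ denotes the dual basis, and $c_I$ the common zero of the $\ell_i$, $i\in I$. Let $\cN(x)$ consist of all the vectors $\nu^I_i$ and the $n$ coordinate vectors. Its cardinality is bounded independently of $x$.

\begin{lemma}\label{diagonal}
For each $(x,\xi)$ there is a basis $I$ such that
\begin{equation}\label{diag1}
|v|_{x,\xi}\sim\sum_{i\in I}\frac{|a_i\cdot v|}{|a_i|^*_{x,\xi}},\qquad\quad |\ell_i(\xi)|\lesssim|a_i|^*_{x,\xi}\quad(i\in I).
\end{equation}
Consequently
\begin{equation}\label{diag2}
|\xi-c_I|_{x,\xi}\lesssim1,\qquad |y|^*_{x,\xi}\sim\max_{i\in I}|a_i|^*_{x,\xi}\,|\nu_i^I\cdot y|,
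\end{equation}
and $V(R)\lesssim(\log R)^n$ for $R\ge2$.
\end{lemma}

\pf Put $\gamma_j=|\ell_j(\xi)|+|a_j|^*_{x,\xi}$. On the ellipsoid $|\eta-\xi|_{x,\xi}\le c$, the maximum of $|\ell_j|$ is at least $c\gamma_j$. The modulus of an affine function is below $\varepsilon$ times its maximum on at most a proportion $C_n\varepsilon$ of an ellipsoid. So this ellipsoid contains a point $\eta$ with $|\ell_j(\eta)|\gtrsim\gamma_j$ for all $j$. By (\ref{slow}) and (\ref{flat}),
\[
|v|_{x,\xi}\sim|v|_{x,\eta}\lesssim\sum_{j=1}^J|a_j\cdot v|/\gamma_j .
\]
In particular the $a_j$ span $\R^n$. Choose a basis $I$ maximizing $|\det(a_i/\gamma_i)_{i\in I}|$. By Cramer's rule, every $a_j/\gamma_j$ is a combination of the $a_i/\gamma_i$, $i\in I$, with coefficients in $[-1,1]$. Hence
\[
|v|_{x,\xi}\lesssim\sum_{i\in I}\frac{|a_i\cdot v|}{\gamma_i}\le\sum_{i\in I}\frac{|a_i\cdot v|}{|a_i|^*_{x,\xi}}\le n|v|_{x,\xi}.
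\]
Taking $v=\nu_i^I$ gives $\gamma_i\lesssim|a_i|^*_{x,\xi}$. This proves (\ref{diag1}), and (\ref{diag2}) follows.

By (\ref{dual}) and (\ref{diag1}), the integrand defining $V$ is at most
\[
C\sum_I|\det(a_i)_{i\in I}|\prod_{i\in I}(1+|\ell_i(\xi)|)^{-1}.
\]
In each term use the $\ell_i$ as variables. Each ranges over an interval of length $2R$, so the integral is $O((\log R)^n)$. \qed

A {\it body} is a compact convex set with non-empty interior, symmetric about the origin. Given a finite set $\cN\subset\R^n$ and $A\ge1$, we say that a body $E$ is {\it $A$-adapted to $\cN$} if
\begin{equation}\label{adapt}
P\subset E\subset AP\qquad\hbox{for some}\qquad P=\{y:|\nu\cdot y|\le t_\nu\ \hbox{for all }\nu\in\cN\},\quad 0<t_\nu\le\infty .
\end{equation}
This property is unchanged when $E$ is dilated.

Let $\varphi\in C_c^\infty(\R^n)$ equal $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. Put $\psi_{-1}=0$, $\psi_0=\varphi$, $\psi_k(\xi)=\varphi(2^{-k}\xi)-\varphi(2^{1-k}\xi)$ for $k\ge1$, and $\widetilde\psi_k=\psi_{k-1}+\psi_k+\psi_{k+1}$. Let $r_k=2^{-\rho k}$. The {\it cubes of level $k$} are
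\[
Q=x_Q+r_k[-1,1]^n,\qquad x_Q\in r_k\Z^n .
\]
The level is regarded as part of the data of $Q$, and we set $\omega_Q(x)=1+|x-x_Q|/r_k$.

\begin{lemma}\label{ell}
Assume also (\ref{temp}). There is an integer $L$ with the following property. For every cube $Q$ of level $k$ there are invertible matrices $\mathbf A_j$ and points $c_j$, $1\le j\le L$, such that
\begin{equation}\label{dominate}
|v|_{x_Q,\xi}\lesssim\sum_{j=1}^L\frac{|\mathbf A_jv|}{1+|\mathbf A_j(\xi-c_j)|},\qquad \xi\in\supp\psi_k .
\end{equation}
The ellipsoids $E_{Q,j}=\{\mathbf A_j^Ty:|y|\le1\}$ lie in the ball $|y|\le\sqrt n\,r_k$. For every $x\in\R^n$ they are $C\omega_Q(x)^{4N}$-adapted to $\cN(x)$.
\end{lemma}

\pf For a unit vector $a$, define
\[
K(x,a)=\big\{y:\ |y|\le r_k,\ \ |y|^*_{x,\xi}\le r_k|a|^*_{x,\xi}\ \hbox{ for all }\xi\in\supp\psi_k\big\}.
\]
By (\ref{dual}) this is a body, and it contains $r_ka$. By (\ref{diag2}), each of its defining inequalities is equivalent, up to a fixed factor, to a system of inequalities $|\nu\cdot y|\le t$ with $\nu\in\cN(x)$. Taking the infimum of $t$ for each $\nu$, we see that $K(x,a)$ is $C$-adapted to $\cN(x)$. By (\ref{temp}), each of $K(x,a)$ and $K(x_Q,a)$ lies in $C\omega_Q(x)^{2N}$ times the other. Thus $K(x_Q,a)$ is $C\omega_Q(x)^{4N}$-adapted to $\cN(x)$.

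Let $j$ run over the pairs $(i,I)$, where $I$ is a basis at $x_Q$ and $i\in I$. Repeat pairs if necessary, so that their number $L$ does not depend on $Q$. Put $c_j=c_I$ and $K_j=K(x_Q,a_i(x_Q))$. By John's theorem choose $\mathbf A_j$ so that $K_j\subset E_{Q,j}\subset\sqrt nK_j$. Since $|\mathbf A_jv|=\max\{y\cdot v:y\in E_{Q,j}\}$, we have
\[
r_k|a_i\cdot v|\le|\mathbf A_jv|\le\sqrt n\,r_k|a_i|^*_{x_Q,\xi}\,|v|_{x_Q,\xi},\qquad\xi\in\supp\psi_k .
\]
If $I$ is the basis that Lemma \ref{diagonal} assigns to $(x_Q,\xi)$, then (\ref{dual}) and (\ref{diag2}) give
$1+|\mathbf A_j(\xi-c_j)|\lesssim r_k|a_i|^*_{x_Q,\xi}$. Now (\ref{dominate}) follows from (\ref{diag1}). \qed

\section{A fundamental maximal estimate}

Let $\cR$ be a countable family of sets $R=z_R+E_R\subset\R^n$, where each $E_R$ is a body. Write $\av_Rf=|R|^{-1}\int_Rf$ and
\[
M_\cR f(x)=\sup_{R\in\cR}\mathbf 1_R(x)\av_R|f| .
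\]
We call $\cR$ {\it $(J,N,A)$-aligned}, where $A\ge1$, if for each $x$ there is a set $\cN(x)$ of at most $J$ vectors such that
\begin{equation}\label{aligned}
\lambda\ge1,\quad x\in z_R+\lambda E_R\quad\Longrightarrow\quad E_R\ \hbox{is $A\lambda^N$-adapted to }\cN(x).
\end{equation}

\noindent{\bf Lemma One}\quad{\it If $\cR$ is $(J,N,A)$-aligned and $1<p<\infty$, then
\begin{equation}\label{max}
\|M_\cR f\|_p\le CA^C\|f\|_p,\qquad C=C(n,J,N,p).
\end{equation}}

When $\cN(x)$ is the coordinate basis for every $x$, this is the strong maximal theorem of Jessen, Marcinkiewicz and Zygmund.

\medskip
\pf We may assume that $\cR$ is finite and, by interpolation with $L^\infty$, that $m=p/(p-1)$ is an integer. By linearization and duality, (\ref{max}) is equivalent to
\begin{equation}\label{dualmax}
\Big\|\sum_R(\av_Rh_R)\mathbf 1_R\Big\|_m\le CA^C\Big\|\sum_Rh_R\Big\|_m\qquad\hbox{for all }0\le h_R\in L^m .
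\end{equation}
We use induction on $n$. The case $n=1$ is the Hardy--Littlewood theorem. Let $n\ge2$ and write $x=(x',t)\in\R^{n-1}\times\R$.

\medskip
{\bf 1.} {\it Reduction to oblique cylinders.} Let $R=z+E$. Let $h(\theta,1)$ be a point of $E$ with largest last coordinate $h$, and put $F=\{y':(y',0)\in2E\}$. If $(y',t)\in E$, then $y'-t\theta\in F$. One of three fixed shifted dyadic grids has an interval $I\supset[z_n-h,z_n+h]$ with $|I|\le12h$. The cylinder
\[
R'=\{(x',t):t\in I,\ x'\in z'+(t-z_n)\theta+F\}
\]
contains $R$. Its center lies in $z+6E$, and $E\subset E_{R'}\subset8E$. So the cylinders form a $(J,N,CA)$-aligned family. We may therefore assume that
\[
R=\{(x',t):t\in I_R,\ x'\in R(t)\},\qquad R(t)=\zeta_R+t\theta_R+F_R,
\]
where all the intervals $I_R$ belong to one dyadic grid.

Put $K=3n^2A$ and $R^*(t)=\zeta_R+t\theta_R+KF_R$. Let $R^*$ be the cylinder over $I_R$ with these slices. For fixed $t$, the family $\{R^*(t):t\in I_R\}$ is $(J,N,AK^N)$-aligned in $\R^{n-1}$. To see this, apply (\ref{aligned}) at $(x',t)$ with $K\lambda$ in place of $\lambda$, and intersect (\ref{adapt}) with the hyperplane $y_n=0$.

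\medskip
{\bf 2.} {\it Boundedly many slopes at each point.} Say that $\theta\in\R^{n-1}$ {\it fits} $R$ if $|I_R|(\theta-\theta_R)\in2n^2AF_R$. In that case
\begin{equation}\label{slide}
R(t')+(t-t')\theta\subset R^*(t),\qquad t,t'\in I_R .
\end{equation}
Let $\Theta(x)$ be the set of $\theta$ such that $(\theta,1)$ is orthogonal to $n-1$ independent vectors of $\cN(x)$. It has at most $J^{n-1}$ elements. We claim that every $R$ containing $x$ is fitted by some $\theta\in\Theta(x)$.

Take $P\subset E_R\subset AP$ as in (\ref{adapt}). Choose $n$ of the vectors $\nu/t_\nu$ with determinant of largest modulus. By Cramer's rule, the parallelepiped $P'$ that they define satisfies $P\subset P'\subset nP$. Write $P'=\sum_i[-1,1]e_i$. Each $e_i$ is orthogonal to $n-1$ of the chosen vectors. Since $E_R\subset AP'$, some $e_i$ equals $s(\theta,1)$ with $|s|\ge|I_R|/(2nA)$. Since $e_i\in nE_R$, we have $s(\theta-\theta_R)\in nF_R$. This proves the claim.

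\medskip
{\bf 3.} {\it Expansion of the $m$-th power.} Put $c_R=\av_Rh_R$ and $S=\sum_Rc_R\mathbf 1_R$. By Step 2,
\[
S(x)\le J^{n-1}\max_\theta\sum_{\theta\text{ fits }R}c_R\mathbf 1_R(x).
\]
Raise this to the power $m$ and integrate. By symmetry,
\begin{equation}\label{expand}
\int S^m\le C\sum c_{R_1}\cdots c_{R_m}|R_1\cap\dots\cap R_m| .
\end{equation}
Here the sum is over the tuples that are fitted by a common $\theta$ and satisfy $I_{R_1}\subset I_{R_i}$ for all $i$. For such a tuple and any $t\in I_{R_1}$, (\ref{slide}) gives
\[
\Big|\bigcap_iR_i\Big|=\int_{I_{R_1}}\Big|\bigcap_iR_i(t')\Big|\,dt'\le|I_{R_1}|\,\Big|\bigcap_iR_i^*(t)\Big| .
\]
Let $c_R(t)=\av_{R(t)}h_R(\cdot,t)$, so that $c_R$ is the mean of $c_R(t)$ over $I_R$. Multiply the last inequality by $c_{R_1}(t)$ and take the mean over $I_{R_1}$. We obtain
\[
c_{R_1}\Big|\bigcap_iR_i\Big|\le\int_{I_{R_1}}c_{R_1}(t)\Big|\bigcap_iR_i^*(t)\Big|\,dt .
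\]
Insert this in (\ref{expand}) and drop the restrictions on the tuple:
\begin{equation}\label{SS}
\int S^m\le C\int S_1S_2^{m-1},\qquad S_1=\sum_Rc_R(t)\mathbf 1_{R^*},\qquad S_2=\sum_Rc_R\mathbf 1_{R^*}.
\end{equation}
For $t\in I_R$ we have
\[
c_R(t)\le K^{n-1}\av_{R^*(t)}h_R(\cdot,t),\qquad c_R=K^{n-1}\av_{R^*(t)}\big(c_R\mathbf 1_{R(t)}\big).
\]
Apply (\ref{dualmax}) in $\R^{n-1}$ for each $t$, and integrate in $t$. This gives
\[
\|S_1\|_m\le CA^C\Big\|\sum_Rh_R\Big\|_m,\qquad\|S_2\|_m\le CA^C\|S\|_m .
\]
Since $\|S\|_m$ is finite, H\"older's inequality in (\ref{SS}) yields (\ref{dualmax}). \qed

\section{Weighted estimates on partial operators}

Assume the hypotheses of Theorem One, and fix $1<s<q<\infty$. For $i\ge0$, let $\cR_i$ consist of all sets $z+\tau E_{Q,j}$ with $z,\tau$ rational, $0<\tau\le2^i$ and $\omega_Q(z)\le2^i$. Here $Q$ runs over the cubes of all levels. If $x\in z+\lambda\tau E_{Q,j}$ and $\lambda\ge1$, then $\omega_Q(x)\lesssim2^i\lambda$. By Lemma \ref{ell}, the family $\cR_i$ is $(C,4N,C2^{4Ni})$-aligned. By Lemma One there is $\kappa>0$ such that
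\[
\cM=\sum_{i\ge0}2^{-\kappa i}M_{\cR_i}
\]
is bounded on $L^{q/s}$. Given $0\le w\in L^q$, define $W$ by $W^s=\sum_{l\ge0}(2\|\cM\|)^{-l}\cM^l(w^s)$. Then
\begin{equation}\label{W}
w\le W,\qquad\|W\|_q\le2\|w\|_q,\qquad\cM(W^s)\le2\|\cM\|\,W^s .
\end{equation}
All constants below are independent of $w$ and $Q$.

Fix a cube $Q$ of level $k$ and write $E_j=E_{Q,j}$. For $a\in\R$, put $W_a=\omega_Q^aW$ and $\|f\|_{W_a}^2=\int|f|^2W_a$. The set $x+\tau E_j$ lies in a member of $\cR_i$ of comparable measure, where $2^i\sim\tau+\omega_Q(x)$. On this set, $\omega_Q$ differs from $\omega_Q(x)$ by a factor at most $C(1+\tau)$. Hence
\begin{equation}\label{A1}
\big(\av_{x+\tau E_j}W_a^s\big)^{1/s}\le C_a(1+\tau)^{\kappa+|a|}\,W_{a+\kappa}(x),\qquad\tau>0 .
\end{equation}
For integers $t\ge0$, let $\Delta^j_t$ be the operator with multiplier $\widetilde\psi_t(\mathbf A_j(\xi-c_j))$.

\begin{lemma}\label{LP}
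For every $a$ and $j$,
\[
\sum_t\|\Delta_t^jf\|^2_{W_a}\le C_a\|f\|^2_{W_{a+\kappa}},\qquad
\Big\|\sum_t\Delta^j_tf_t\Big\|^2_{W_a}\le C_a\sum_t\|f_t\|^2_{W_{a+\kappa}} .
\]
\end{lemma}

\pf We use only (\ref{A1}). After a modulation and a linear change of variables, we may assume that $c_j=0$, that $\mathbf A_j$ is the identity, and that $E_j$ is the unit ball. Tile $\R^n$ by unit cubes $P$. To estimate the integral over $P$, split each input into its parts on $3P$ and off $3P$.

Let $M$ be the centered Hardy--Littlewood operator and put $u=(M(\mathbf 1_PW_a^s))^{1/s}$. By Coifman and Rochberg \cite{CR}, $u$ is an $A_1$ weight with constant depending only on $n$ and $s$. For an $A_2$ weight $u$, the weighted Littlewood--Paley theorem \cite{K} and its dual state that both inequalities hold with $u$ on each side. Now $W_a\le u$ almost everywhere on $P$, and $u\le C_aW_{a+\kappa}$ on $3P$ by (\ref{A1}). Summing over $P$ bounds the contribution of the first parts.

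For $|z|\ge1$, the kernel of $\Delta_t^j$ is at most $C_a2^{-t}\vartheta(z)$, where $\vartheta(z)=(1+|z|)^{-n-1-\kappa-|a|}$. We have $(\vartheta*|f|)^2\lesssim\vartheta*|f|^2$, and $\vartheta*W_a\le C_aW_{a+\kappa}$ by (\ref{A1}). This bounds the contribution of the second parts. \qed

\begin{lemma}\label{mult}
Suppose that $m$ is supported in $\supp\psi_k$ and satisfies
\begin{equation}\label{frozen}
|\partial_{v_1}\cdots\partial_{v_l}m(\xi)|\le C_l\,|v_1|_{x_Q,\xi}\cdots|v_l|_{x_Q,\xi},\qquad l\ge0 .
\end{equation}
Then $\|m(D)f\|_{W_a}\le C_a\|f\|_{W_{a+3L\kappa}}$ for every $a$.
\end{lemma}

\pf For a tuple $\mathbf t=(t_1,\dots,t_L)$ of non-negative integers, put
\[
m_{\mathbf t}(\xi)=m(\xi)\prod_j\psi_{t_j}(\mathbf A_j(\xi-c_j)),\qquad\Delta_{\mathbf t}=\prod_j\Delta^j_{t_j},\qquad\|v\|_{\mathbf t}=\sum_j2^{-t_j}|\mathbf A_jv| .
\]
Then $m(D)=\sum_{\mathbf t}\Delta_{\mathbf t}\,m_{\mathbf t}(D)\,\Delta_{\mathbf t}$. In the norm $\|\cdot\|_{\mathbf t}$, the support of $m_{\mathbf t}$ has diameter at most $4L$, and by (\ref{dominate}) all derivatives of $m_{\mathbf t}$ are bounded. The unit ball of the dual norm is the Minkowski sum $P_{\mathbf t}=\sum_j2^{-t_j}E_j$. Write $\mu_E=|E|^{-1}\mathbf 1_E$. Integration by parts gives, for every $b>0$,
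\begin{equation}\label{kernel}
|\check m_{\mathbf t}|\le C_b\sum_{i\ge0}2^{-ib}\mu_{2^iP_{\mathbf t}} .
\end{equation}

Any two bodies satisfy $\mu_{E+F}\le8^n\mu_{2E}*\mu_{2F}$. Indeed, $\mathbf 1_{2E}*\mathbf 1_{2F}\ge|E\cap F|$ on $E+F$. Also $\mathbf 1_E*\mathbf 1_F\le2^n|E\cap F|$, and integrating this gives $|E||F|\le2^n|E\cap F||E+F|$.

Hence $\mu_{2^iP_{\mathbf t}}$ is at most a constant times the convolution of the $L$ functions $\mu_{2^{L+i-t_j}E_j}$. Apply (\ref{A1}) $L$ times and take $b$ large in (\ref{kernel}). By the Cauchy--Schwarz inequality,
\[
\|m_{\mathbf t}(D)f\|_{W_a}\le C_a\|f\|_{W_{a+L\kappa}} .
\]
Finally, use each inequality of Lemma \ref{LP} $L$ times:
\[
\|m(D)f\|^2_{W_a}\le C_a\sum_{\mathbf t}\|m_{\mathbf t}(D)\Delta_{\mathbf t}f\|^2_{W_{a+L\kappa}}
\le C_a\sum_{\mathbf t}\|\Delta_{\mathbf t}f\|^2_{W_{a+2L\kappa}}\le C_a\|f\|^2_{W_{a+3L\kappa}} .
\]
\qed

Let $\sigma\in S(g)$. The {\it partial operator} $T_k$ has symbol $\sigma_k(x,\xi)=\sigma(x,\xi)\psi_k(\xi)$.

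\begin{lemma}\label{partial}
The operators $T_k$ and $T_k^*$ are bounded on $L^2(W)$, uniformly in $k$ and $w$.
\end{lemma}

\pf Take $\chi\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$. For $Q$ of level $k$, expand in a Fourier series on $Q$:
\[
\chi\Big(\frac{x-x_Q}{r_k}\Big)\sigma_k(x,\xi)=\mathbf 1_Q(x)\sum_{\gamma\in\Z^n}(1+|\gamma|)^{-n-1}e^{\pi i\gamma\cdot x/r_k}\,m_{Q,\gamma}(\xi).
\]
By (\ref{type}), (\ref{symbol}) and (\ref{temp}), the functions $r_k^{|\beta|}\partial_x^\beta\sigma_k(x,\cdot)$ satisfy (\ref{frozen}) uniformly for $x\in Q$. Integration by parts in $x$ shows that the $m_{Q,\gamma}$ satisfy (\ref{frozen}) uniformly in $Q$ and $\gamma$. It therefore suffices to bound $\sum_Q\mathbf 1_Qm_Q(D)$ and its adjoint, where $m_Q=m_{Q,\gamma}$ for a fixed $\gamma$.

The cubes of level $k$ have bounded overlap, $\omega_Q\sim1$ on $Q$, and $\sum_Q\omega_Q^{-n-1}\lesssim1$. Lemma \ref{mult} with $a=-n-1-3L\kappa$ gives
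\[
\int\Big|\sum_Q\mathbf 1_Qm_Q(D)f\Big|^2W\lesssim\sum_Q\int|f|^2\omega_Q^{-n-1}W\lesssim\int|f|^2W .
\]
The Cauchy--Schwarz inequality and Lemma \ref{mult} with $a=n+1$ give
\[
\int\Big|\sum_Q\overline{m_Q}(D)(\mathbf 1_Qf)\Big|^2W\lesssim\sum_Q\int|\overline{m_Q}(D)(\mathbf 1_Qf)|^2\omega_Q^{n+1}W\lesssim\sum_Q\int_Q|f|^2W .
\]
\qed

\section{Conclusion of the proof of Theorem One}

Let $p>2$ and $q=p/(p-2)$. For $w\ge0$ with $\|w\|_q=1$, Lemma \ref{partial} and (\ref{W}) give
\[
\int\sum_k|T_kf_k|^2w\lesssim\int\sum_k|f_k|^2W\lesssim\Big\|\sum_k|f_k|^2\Big\|_{p/2}.
\]
Hence
\begin{equation}\label{vector}
\Big\|\Big(\sum_k|T_kf_k|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p .
\end{equation}
The same holds for the adjoints. By duality and interpolation, (\ref{vector}) holds for all $1<p<\infty$.

Write $\sigma_k=\sigma_k^\sharp+\sigma_k^\flat$, where $\sigma_k^\sharp=\varphi(2^{3-k}D_x)\sigma_k$, and correspondingly $T_k=T_k^\sharp+T_k^\flat$. We have $|\partial_\xi^\alpha\partial_x^\beta\sigma_k|\lesssim2^{\rho k|\beta|}$ with $\rho<1$. So $|\partial_\xi^\alpha\sigma_k^\flat|\le C_{\alpha,b}2^{-bk}$ for every $b$. The kernel of $T_k^\flat$ is then at most $C2^{-k}(1+|x-y|)^{-n-1}$, and
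\[
\sum_k\|T_k^\flat f\|_p\lesssim\|f\|_p .
\]
For $k\ge1$, the Fourier transform of $T_k^\sharp f$ is supported in $2^{k-2}\le|\xi|\le2^{k+2}$. Also $T_k=T_k\widetilde\psi_k(D)$. For Schwartz $f$, the classical Littlewood--Paley inequalities and (\ref{vector}) now give
\begin{align*}
\|T_\sigma f\|_p&\lesssim\|f\|_p+\Big\|\Big(\sum_k|T_k^\sharp f|^2\Big)^{1/2}\Big\|_p\\
&\lesssim\|f\|_p+\Big\|\Big(\sum_k|T_k\widetilde\psi_k(D)f|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p .
\end{align*}
This proves Theorem One. \qed

\section{Classification of tame metrics}

In this section $g$ is tame. We use the following standard facts; see \cite{vdD,DM}.

\smallskip
{\bf(O1)} First-order constructions preserve definability. In particular, images, derivatives, suprema and infima of definable families are definable.

{\bf(O2)} The domain $Z\subset\R^a\times\R^b$ of a definable map is a finite union of $C^1$ cells on which the map is $C^1$. Two points in the same fiber of a cell over $\R^a$ are joined in that fiber by a $C^1$ path depending definably on the two points. One takes a straight segment in the standard parametrization of the cell by a cube.

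{\bf(O3)} For a definable family of functions of one variable, each domain splits into a bounded number of points and open intervals on which the function is monotone. These points and the endpoints depend definably on the parameter.

{\bf(O4)} A definable non-decreasing function $F:[1,\infty)\to\R$ is $O(R^N)$ for some $N$. If it is $O(R^\varepsilon)$ for every $\varepsilon>0$, then it is bounded, since otherwise its inverse would violate the first statement.

\begin{lemma}\label{tametemp}
For some $N$ and all $v\ne0$,
\[
\big(|v|_{y,\eta}/|v|_{x,\xi}\big)^{\pm1}\lesssim\big(1+\jx^\rho|x-y|+\jx^{-\rho}|\xi-\eta|\big)^N .
\]
In particular, (\ref{temp}) holds.
\end{lemma}

\pf Let $F(R)$ be the supremum of the left side when the bracket on the right is at most $R$. Because $\rho<1$, the weight $\langle\cdot\rangle$ changes by a factor at most $C_R$ on the segment from $\xi$ to $\eta$. By (\ref{type}), the segment from $(x,\xi)$ to $(y,\eta)$ splits into $C_R$ steps to which (\ref{slow}) applies. So $F$ is finite, and (O4) applies. \qed

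Write $|v|_{x,\xi}=|G_0v|$, where $G_0=G_0(x,\xi)$ is upper triangular with positive diagonal. We identify affine maps of $\R^n$ with matrices of size $n+1$ acting on vectors $(\eta,1)$. The map $\eta\mapsto G_0(\eta-\xi)$ is then
\[
G(x,\xi)=\begin{pmatrix}G_0&-G_0\xi\\0&1\end{pmatrix}=\mathbf D\,U,\qquad\mathbf D=\diag(d_1,\dots,d_n,d_{n+1}),\quad d_{n+1}=1 .
\]
Here $U$ is {\it unitriangular}, that is, upper triangular with diagonal entries $1$. All these matrices are definable. Put $d_0=\jx$. For $\delta=(\delta_0,\dots,\delta_n)\in(0,\infty)^{n+1}$, let
\[
Z(x,\delta)=\{\xi:\ \delta_l\le d_l(x,\xi)\le2\delta_l\ \hbox{ for }0\le l\le n\}.
\]
Split $\{(x,\delta,\xi):\xi\in Z(x,\delta)\}$ into finitely many cells on which $U$ is $C^1$. Their fibers over $(x,\delta)$ will be called {\it pieces}. Each $Z(x,\delta)$ is a union of boundedly many pieces.

\medskip
\noindent{\bf Property B}\quad{\it We have $\|G(x,\xi)G(x,\xi')^{-1}\|\lesssim1$ whenever $\xi$ and $\xi'$ lie in the same piece of some $Z(x,\delta)$.}

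\medskip
We show that Property B implies flatness, and that each of (v) and (i) implies Property B.

\begin{lemma}\label{Bflat}
If Property B holds, then $g$ is flat.
\end{lemma}

\pf We prove the following for $r=1,\dots,n+1$. There is a finite definable partition of $\R^{2n}$ such that, on each part $Y$,
\begin{equation}\label{factor}
G=P\,\mathbf D\,U_r\,\Pi .
\end{equation}
Here $P,U_r,\Pi$ are definable and unitriangular, $P$ is bounded, $\Pi$ depends only on $x$, and $(U_r)_{ij}=0$ for $0<j-i<r$. Note that $P^{-1}$ is then bounded too. For $r=1$, take $P$ and $\Pi$ to be the identity. Assume (\ref{factor}) for some $r\le n$.

\medskip
{\bf 1.} Fix $Y$ and $1\le i\le n+1-r$. Put $u=(U_r)_{i,i+r}$ and $\tau=d_{i+r}/d_i$. Take two points $(x,\xi),(x,\xi')\in Y$, and mark values at the second by a prime. Then
\[
P^{-1}GG'^{-1}P'=\mathbf DU_rU_r'^{-1}\mathbf D'^{-1},
\]
and the $(i,i+r)$ entry of this matrix is $d_i(u-u')/d'_{i+r}$. By Property B,
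\begin{equation}\label{osc}
|u-u'|\lesssim\tau\qquad\hbox{if $\xi$ and $\xi'$ lie in the same piece.}
\end{equation}

{\bf 2.} Let $\Omega(x,t)=\{u(x,\xi):(x,\xi)\in Y,\ \tau(x,\xi)\le t\}\subset\R$. We claim that
\begin{equation}\label{measure}
|\Omega(x,t)|\lesssim t .
\end{equation}
Define $\Omega(x,t,\delta,\lambda)$ in the same way, with the further conditions $\delta_l\le d_l\le\lambda\delta_l$ for $0\le l\le n$. These conditions confine $\xi$ to $O((\log2\lambda)^{n+1})$ pieces. So this set has measure $O(t(\log2\lambda)^{n+1})$, by (\ref{osc}).

Let $F(\lambda)$ be the supremum of $|I|/t$ over all $x,t,\delta$ and all intervals $I\subset\Omega(x,t,\delta,\lambda)$. It is definable, non-decreasing and $O((\log2\lambda)^{n+1})$. By (O4) it is bounded. By (O3), the number of components of $\Omega(x,t,\delta,\lambda)$ is also bounded. So its measure is $O(t)$ uniformly in all parameters. Taking $\delta_l=\lambda^{-1/2}$ and letting $\lambda\to\infty$ proves (\ref{measure}).

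\medskip
{\bf 3.} On the range of $u(x,\cdot)$, define
\[
h_x(s)=\inf\{\tau(x,\xi):(x,\xi)\in Y,\ u(x,\xi)=s\},
\]
and split its domain as in (O3). Suppose that $u=u(x,\xi)$ lies in an interval $(\alpha,\beta)$ on which $h_x$ is non-decreasing. Then $(\alpha,u]\subset\Omega(x,2\tau)$, where $\tau=\tau(x,\xi)$. By (\ref{measure}), $\alpha$ is finite and $u-\alpha\lesssim\tau$. If $h_x$ is non-increasing, then $\beta-u\lesssim\tau$ in the same way. Thus $u$ is always within $C\tau$ of one of finitely many definable functions of $x$.

\medskip
{\bf 4.} Restore the index $i$. After a finite definable subdivision of $Y$, we have $|u_i-e_i(x)|\lesssim d_{i+r}/d_i$ for every $i$, with $e_i$ definable. Let $\Pi_1$ and $P_1$ be the unitriangular matrices whose $(i,i+r)$ entries are $e_i$ and $u_i-e_i$ respectively, and whose other off-diagonal entries vanish. Then $\mathbf DP_1\mathbf D^{-1}$ is bounded, and $U_{r+1}=P_1^{-1}U_r\Pi_1^{-1}$ vanishes on the first $r$ superdiagonals. The identity
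\[
G=(P\mathbf DP_1\mathbf D^{-1})\,\mathbf D\,U_{r+1}\,(\Pi_1\Pi)
\]
completes the induction.

\medskip
For $r=n+1$ we get $G=P\mathbf D\Pi(x)$ on each part. Write $\Pi(x)(\eta,1)=(\ell_1(\eta),\dots,\ell_n(\eta),1)$, where $\ell_i(\eta)=a_i\cdot\eta-b_i$ and $a_i\ne0$. Since $G$ maps $(\xi,1)$ to $(0,1)$, we have $d_i|\ell_i(\xi)|\lesssim1$. Therefore
\[
|v|_{x,\xi}=|G(v,0)|\lesssim\sum_{i=1}^nd_i|a_i\cdot v|\lesssim\sum_{i=1}^n\frac{|a_i\cdot v|}{|\ell_i(\xi)|}.
\]
Normalizing the $\ell_i$ and collecting them from all the parts gives (\ref{flat}). \qed

On $Z(x,\delta)$ it is convenient to freeze the diagonal. Put
\[
H(\xi)=\diag(\delta_1,\dots,\delta_n,1)\,U(x,\xi).
\]
Then $GH^{-1}$ is diagonal with entries in $[1,2]$, so Property B may be stated with $H$ in place of $G$. The matrices $H(\xi)H(\xi')^{-1}$ are unitriangular. As an affine map, $H(\xi)$ is $\eta\mapsto H_0(\xi)(\eta-\xi)$, where $|H_0(\xi)v|\le|v|_{x,\xi}\le2|H_0(\xi)v|$. By (\ref{slow}),
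\begin{equation}\label{near}
|\xi'-\xi|_{x,\xi}\le c\quad\Longrightarrow\quad\big\|\big(H(\xi)H(\xi')^{-1}\big)^{\pm1}\big\|\lesssim1 .
\end{equation}

\begin{lemma}\label{volB}
Condition {\rm(v)} implies Property B.
\end{lemma}

\pf Let $F(R)$ be the supremum of $\|H(\xi)H(\xi')^{-1}\|$ over all pairs lying in one piece with $\delta_0\le R$. Fix such a piece and a small constant $\varepsilon>0$. Choose a maximal set of points $\xi_1,\dots,\xi_\nu$ of the piece for which the ellipsoids $|\eta-\xi_a|_{x,\xi_a}<\varepsilon$ are disjoint. By (\ref{type}) these ellipsoids lie in $|\eta|\le CR$. By (\ref{slow}), each contributes at least a fixed amount to the integral defining $V(CR)$. So $\nu\lesssim V(CR)$.

By maximality and (\ref{slow}), the open ellipsoids $|\eta-\xi_a|_{x,\xi_a}<c$ cover the piece. The piece is connected. Hence any two of its points are joined by a chain of at most $2\nu$ steps within it, each governed by (\ref{near}). A product of $n+1$ strictly upper triangular matrices vanishes, so a product of at most $2\nu$ bounded unitriangular matrices has norm $O(\nu^n)$. Thus $F(R)\lesssim V(CR)^n$. By (v) and (O4), $F$ is bounded. \qed

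To treat (i) we need two more lemmas. Write $\|m\|_{M_p}$ for the norm of $m(D)$ on $L^p$.

\begin{lemma}\label{freeze}
Assume {\rm(i)}. Let $\sigma$ range over a bounded subset of $S(g)$, each $\sigma$ being supported in a region $\lambda/4\le\jx\le4\lambda$. Then $\|\sigma(x_0,\cdot)\|_{M_p}\lesssim1$, uniformly in $\sigma$, $\lambda$ and $x_0$.
\end{lemma}

\pf By the closed graph theorem, bounded subsets of $S(g)$ give uniformly bounded operators on $L^p$. Put $r=\lambda^{-\rho}$. By (\ref{type}), for fixed $\alpha,\beta$ the symbols $\sigma_{\alpha\beta}=r^{|\beta|-|\alpha|}\partial_\xi^\alpha\partial_x^\beta\sigma$ form a bounded set. Let $m_\alpha=\sigma_{\alpha0}(x_0,\cdot)$ and
\[
F(x,y)=\int e^{2\pi ix\cdot\xi}\sigma_{\alpha0}(x+y,\xi)\widehat f(\xi)\,d\xi .
\]
Then $r^{|\beta|}\partial_y^\beta F(x,y)=T_{\sigma_{\alpha\beta}}[f(\cdot-y)](x+y)$, whose $L^p(dx)$ norm is $O(\|f\|_p)$. Also $m_\alpha(D)f(x)=F(x,x_0-x)$. Sobolev's inequality on the ball $|y|\le r$ therefore gives
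\[
\|m_\alpha(D)f\|_{L^p(B(z,r))}\lesssim\|f\|_p
\]
for $z=x_0$. By translation invariance it holds for all $z$.

Write $f=Ph$, where $P(x)=(1+|x-z|^2/r^2)^n$. Leibniz' formula reads
\[
m_0(D)f=\sum_{|\alpha|\le2n}\frac{(2\pi i)^{-|\alpha|}}{\alpha!}\,\big(r^{|\alpha|}\partial^\alpha P\big)\,m_\alpha(D)h .
\]
Hence $\int_{B(z,r)}|m_0(D)f|^p\lesssim\int|f|^pP^{-p}$. Integrating in $z$ finishes the proof. \qed

\begin{lemma}\label{counter}
Let $\Phi(\eta)=\Phi_0\eta+b$, where $\Phi_0$ is unitriangular and $|b|\ge2$. Let $\phi$ be smooth and supported in the open unit ball, with $\check\phi\ge0$ and $\check\phi(0)>0$. If $1<p<\infty$ and $p\ne2$, then
\[
\sup_{M\ge1}\ \sup_{\epsilon_j=\pm1}\Big\|\sum_{j=1}^M\epsilon_j\,\phi\circ\Phi^j\Big\|_{M_p}=\infty .
\]
\end{lemma}

This is proved in Section 7.

\begin{lemma}\label{LpB}
Condition {\rm(i)} implies Property B.
\end{lemma}

\pf Assume (i), and suppose that Property B fails.

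\medskip
{\bf 1.} Along a path $\xi(t)$, $0\le t\le1$, given by (O2) in a piece, put $H(t)=H(\xi(t))$ and $\Gamma(t)=H'(t)H(t)^{-1}$. This matrix is strictly upper triangular. Measure length along the path by $\|\Gamma(t)\|\,dt$, and let $\Lambda$ be the total length. Since $\|H(1)H(0)^{-1}\|\le e^\Lambda$, there is a sequence of paths with $\Lambda\to\infty$.

By (O3), each of these paths has an arc of length $\gtrsim\Lambda$ inside which $\Gamma\ne0$ and all entries of $\Gamma/\|\Gamma\|$ are monotone. Cut this arc into $\lfloor\sqrt\Lambda\rfloor$ parts of equal length. On one of them, $\Gamma/\|\Gamma\|$ varies by $O(\Lambda^{-1/2})$. Reparametrize that part by its length $s\ge0$. Along a subsequence, $\Gamma/\|\Gamma\|$ converges uniformly on these parts to a strictly upper triangular matrix $\Gamma_\infty$ of norm $1$. Hence
\begin{equation}\label{limit}
H(s)H(s')^{-1}\longrightarrow e^{(s-s')\Gamma_\infty},\qquad s,s'\ge0 .
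\end{equation}
The affine map on the left sends the origin to $H_0(\xi(s))(\xi(s')-\xi(s))$.

If every $e^{s\Gamma_\infty}$ fixed the origin, then (\ref{near}) would bound $\|e^{s\Gamma_\infty}\|$ uniformly in $s$. This is impossible for a non-zero nilpotent $\Gamma_\infty$. So $e^{s\Gamma_\infty}(0)$ is a non-constant polynomial in $s$. Choose $s_0>0$ such that $|e^{s\Gamma_\infty}(0)|\ge2$ for $|s|\ge s_0$, and put $\Phi=e^{s_0\Gamma_\infty}$.

\medskip
{\bf 2.} Fix $M$. Let $\xi_j=\xi(js_0)$ and $X_j=(x,\xi_j)$ for $1\le j\le M$. Far enough along the sequence,
\begin{equation}\label{sep}
g_{X_j}(X_l-X_j)=|\xi_l-\xi_j|_{x,\xi_j}\ge1,\qquad l\ne j .
\end{equation}
Choose $\phi$ as in Lemma \ref{counter}, supported in $|\eta|\le\varepsilon$ and with $\phi(0)=1$. A multiple of the convolution square of an even non-negative bump will do. Completing the square, we find matrices $P_j,P_j'$ with
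\[
g_{X_j}(y,v)^2=|v+P_jy|^2_{x,\xi_j}+|P'_jy|^2 .
\]
Define
\[
\sigma_j(x+y,\eta)=\phi\big(H_0(\xi_j)(\eta-\xi_j+P_jy)\big)\,\phi(P_j'y).
\]
It is supported where $g_{X_j}(\cdot-X_j)\le3\varepsilon$. Fix $\varepsilon$ small, depending only on $g$. By (\ref{slow}) and (\ref{sep}) these supports are disjoint, and by (\ref{type}) they lie in $\delta_0/4\le\langle\eta\rangle\le4\delta_0$. By (\ref{slow}) again, the sums $\sum_j\epsilon_j\sigma_j$ lie in a bounded subset of $S(g)$ independent of $M$, the signs and the path. Lemma \ref{freeze} gives
\[
\Big\|\sum_{j=1}^M\epsilon_j\,\phi\circ H(js_0)\Big\|_{M_p}\le C .
\]
This bound is preserved by affine changes of variable and by bounded pointwise limits. Compose with $H(0)^{-1}$ and use (\ref{limit}). We get $\|\sum_{j\le M}\epsilon_j\,\phi\circ\Phi^j\|_{M_p}\le C$ for all $M$ and all signs, contradicting Lemma \ref{counter}. \qed

\noindent{\bf Proof of Theorem Two}\quad Lemma \ref{tametemp} and Theorem One give (iii)$\Rightarrow$(ii). Lemma \ref{diagonal} gives (iii)$\Rightarrow$(iv). The implications (ii)$\Rightarrow$(i) and (iv)$\Rightarrow$(v) are trivial. By Lemmas \ref{LpB} and \ref{volB}, each of (i) and (v) implies Property B. By Lemma \ref{Bflat}, Property B implies (iii). \qed

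\noindent{\bf Proof of Corollary \ref{alg}}\quad Define
\[
g_X(y,v)^2=\jx^{2\rho}|y|^2+g^1_X(0,v)^2+g^2_X(0,v)^2 .
\]
Then $g^1,g^2\lesssim g$, and it follows that $g$ is a tame metric of type $\rho$. It is flat because $g^1$ and $g^2$ are, so it satisfies (ii). By (\ref{type}), its symplectic dual norm satisfies
\[
g^\sigma_X(y,v)\gtrsim\jx^\rho|y|+\jx^{-\rho}|v|\gtrsim g_X(y,v).
\]
So a constant multiple of $g$ obeys the uncertainty principle, and it is temperate in H\"ormander's sense by Lemma \ref{tametemp}. It is also slowly varying and even in $v$. For a metric with these four properties, the operators $T_\sigma$ with $\sigma\in S(g)$ form an algebra \cite[Theorems 18.5.4 and 18.5.10]{H}. \qed

\section{Proof of the multiplier counterexample}

We prove Lemma \ref{counter}. By duality we may take $p<2$. Let $S_j$ have multiplier $\phi\circ\Phi^j$, and suppose that the supremum is finite. Apply $\sum_j\epsilon_jS_j$ to $\sum_l\epsilon'_lf_l$, with two independent sequences of random signs. Khintchine's inequality gives, uniformly in $M$,
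\begin{equation}\label{Khin}
\Big\|\Big(\sum_{j\le M}\sum_l|S_jf_l|^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_l|f_l|^2\Big)^{1/2}\Big\|_p .
\end{equation}

\noindent{\bf Case One}\quad Suppose that $\Phi_0$ is the identity. The functions $\phi(\cdot+jb)$ have disjoint supports. Use a single function $f$, with $\widehat f=\sum_{j\le M}\phi(\cdot+jb)$. Then $|S_jf|=\check\phi*\check\phi$ for each $j$, while
\[
\|f\|_p=\Big\|\check\phi(x)\sum_{j\le M}e^{-2\pi ijb\cdot x}\Big\|_p\lesssim M^{1-1/p}.
\]
So (\ref{Khin}) gives $M^{1/2}\lesssim M^{1-1/p}$, which is false.

\medskip
\noindent{\bf Case Two}\quad Suppose that $\Phi_0$ is not the identity. The multiplier $\phi\circ\Phi^j$ is a translate of $\phi\circ\Phi_0^j$. The kernel of the latter dominates a fixed multiple of the indicator of $(\Phi_0^T)^jB$, for a small ball $B$ centered at the origin. Keep only the terms $l=j$ in (\ref{Khin}), and modulate each $f_j$. For $f_j\ge0$ we obtain
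\begin{equation}\label{Meyer}
\Big\|\Big(\sum_j(\mathcal A_jf_j)^2\Big)^{1/2}\Big\|_p\lesssim\Big\|\Big(\sum_jf_j^2\Big)^{1/2}\Big\|_p,
\end{equation}
where $\mathcal A_jf(x)$ is the average of $f$ over $x+(\Phi_0^T)^jB$.

There are independent vectors $w_1,w_2$ with $\Phi_0w_1=w_1+w_2$ and $\Phi_0w_2=w_2$. The surjection $\pi(x)=(w_1\cdot x,w_2\cdot x)$ intertwines $\Phi_0^T$ with the shear $\Sigma(x_1,x_2)=(x_1+x_2,x_2)$. Let $x''$ be the component of $x$ in $\ker\pi$. Test (\ref{Meyer}) on functions $h_j(\pi x)\mathbf 1_{\{|x''|\le R\}}$ and let $R\to\infty$. This gives (\ref{Meyer}) in $\R^2$ for the averages over $\Sigma^j[-\delta,\delta]^2$, with a fixed $\delta>0$. After rescaling the two coordinates, these sets become
\[
\{|x_2|\le1,\ \ |x_1-jx_2/M|\le1/M\},\qquad1\le j\le M .
\]
Given finitely many slopes $\theta_l\in[0,1]$, choose distinct $j_l$ with $j_l/M\to\theta_l$ as $M\to\infty$. By Fatou's lemma, (\ref{Meyer}) holds with a uniform constant for indicators of open sets and the operators
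\[
\mathcal A_lf(x)=\int_{-1}^1f\big(x-t(\theta_l,1)\big)\,dt .
\]

We now use the Besicovitch construction \cite[Chapter X, Section 1]{S}. For each $\varepsilon>0$ there are finitely many congruent open rectangles $R_l$ of length $1$, with $\sum_l|R_l|=1$ and $|\bigcup_lR_l|<\varepsilon$, whose translates $\widetilde R_l$ by two units along their long sides are pairwise disjoint. At least a quarter of them have directions in one arc of length $\pi/4$. Keep these, rotate them so that their slopes $\theta_l$ lie in $[0,1]$, and shrink the picture by a factor $3$. Then $\mathcal A_l\mathbf 1_{R_l}\gtrsim1$ on $\widetilde R_l$. By (\ref{Meyer}) and H\"older's inequality,
\[
1\lesssim\Big\|\Big(\sum_l\mathbf 1_{R_l}\Big)^{1/2}\Big\|_p\le\Big|\bigcup_lR_l\Big|^{\frac1p-\frac12}\Big(\sum_l|R_l|\Big)^{1/2}\le\varepsilon^{\frac1p-\frac12}.
\]
This is false for small $\varepsilon$. \qed

\end{document}
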